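\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[sort]{cite}
\usepackage{fullpage}

\newcommand{\E}{\mathbb E}
\newcommand{\U}{\mathbb U}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\match}{\mathsf{match}}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{The Space Needed to Estimate Matchings in a Stream is Quasi-Polynomial in the Arboricity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We determine, up to a polynomial, the space that a one-pass stream algorithm needs to estimate the maximum matching size, as a function of the arboricity and the approximation factor. The input is a simple graph on $n$ vertices whose edges are inserted in adversarial order. It is promised to have arboricity at most $\alpha$, that is, to be a union of $\alpha$ forests. This problem has been studied for over a decade \cite{EHLMO,BS,CJMM,MV,AKL,Jowhari}; see \cite{McGregor26} for a recent account.

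The best published guarantee in polylogarithmic space is due to McGregor and Vorotnikova~\cite{MV}. Refining an algorithm of Cormode et al.~\cite{CJMM}, they obtained an $(\alpha+2)(1+\epsilon)$-approximation in $O(\epsilon^{-2}\log^2 n)$ space\footnote{Space is measured in bits. A $K$-approximation of $\mu$ is a number in $[\mu/K,\mu]$. Our algorithms succeed with high probability, and our lower bound holds for randomized algorithms that succeed with probability $2/3$.}. At the other extreme, the greedy algorithm gives a $2$-approximation in $O(n)$ space. One might hope for a constant factor in $\poly(\alpha,\log n)$ space, especially as $O(\log^2 n)$ space achieves this on every graph when the order is random~\cite{FHM}. The published randomized lower bounds known to us leave this open, since they either concern factors below $2$ \cite{EHLMO,BS,AKL} or use deletions \cite{AKL}. We show that the space required for a $K$-approximation is
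\[
\alpha^{\Theta(\log\alpha/\log K)}
\]
for all $2+\epsilon\le K\le\alpha^{c}$, where $c>0$ is an absolute constant. This holds up to a factor $\log^2 n$, and until the bound becomes polynomial in $n$; Theorem~\ref{thm:main} gives the exact statement. In particular:
\begin{itemize}
\item A $(2+\epsilon)$-approximation is possible in $2^{O_\epsilon(\log^2\alpha)}\log^2 n$ space, and every constant factor requires $2^{\Omega(\log^2\alpha)}$ space once $n$ is large. Hence polylogarithmic space gives a constant factor if and only if $\alpha\le 2^{O(\sqrt{\log\log n})}$.
\item In $\poly(\alpha,\log n)$ space, one can achieve the factor $O(\alpha^{\delta})$ for any fixed $\delta>0$, but not $\alpha^{o(1)}$.
\item Every constant factor requires $n^{\Omega(1)}$ space on bipartite graphs of maximum degree $2^{\sqrt{\log n}}$.
\end{itemize}
As a by-product, we get a $1.89$-approximation in $O(n)$ space when $\alpha\le 2^{c\sqrt{\log n}}$. Such graphs can be too large for a semi-streaming algorithm to store. For comparison, on unrestricted graphs no semi-streaming algorithm can \emph{find} a matching within a constant factor below $2$~\cite{AJX}.

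Our algorithms combine the sampling scheme of \cite{CJMM,MV}, Solomon's sparsifier \cite{Solomon}, and neighborhood exploration in the manner of Parnas and Ron \cite{PR}. The new ingredient is an estimator of small radius that only looks forward in time. Our lower bound starts from the layered graphs of Kuhn et al.~\cite{KMW}. Graphs of this kind have been used against algorithms that see random edge samples \cite{KMNT}, and against non-adaptive local algorithms \cite{ABGS}. In the latter model, a constant factor at maximum degree $\Delta$ costs $\Delta^{\Theta(\log\Delta/\log\log\Delta)}$ queries. Streams turn out to be harder. We show that they can only be explored forward in time, and we exploit this by letting the same vertices play every layer in turn.

\section{Results}

Let $\match(G)$ denote the maximum matching size of $G$, and write $\mu=\match(G)$ for the input graph. Write $f\succeq e$ if the edge $f$ arrives no earlier than $e$. Let $G_D$ consist of the edges that are among the last $D$ to arrive at both of their endpoints; this is the subgraph considered in \cite{CJMM,MV}. For edge weights $x$ and an edge $e$ at a vertex $v$, define
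\[
|x|=\sum_f x_f~,\qquad x(v)=\sum_{f\ni v}x_f~,\qquad x(v,e)=\sum_{f\ni v,\ f\succeq e}x_f~.
\]
Since $G$ has a vertex cover of size $2\mu$, nonnegative weights satisfy
\begin{equation}\label{eq:cover}
|x|\le 2\mu\max_v x(v)~.
\end{equation}

\subsection{A Local Estimator}
Call a rule for weighting the edges of $G_D$ \emph{$r$-local} if the weight of $e$ is determined by the chains $e=e_0\prec e_1\prec\dots\prec e_j$ in $G_D$ with $j\le r$ and consecutive edges adjacent, together with the arrival times of their edges. We construct local weights whose total approximates $\mu$. First we recall that little is lost in passing to $G_D$.

\begin{lemma}[cf.~\cite{Solomon}]\label{lem:sparse}
If $D\ge 8\alpha$ then $\match(G_D)\ge(1-8\alpha/D)\mu$.
\end{lemma}

\begin{proof}
Let $M$ be a maximum matching, let $H$ be the set of vertices of degree more than $D$, and let $X=H\cup V(M)$. Let each vertex of $H$ mark its last $D$ edges. At most $2\alpha|X|$ marks fall on edges inside $X$. The other marked edges lie in $G_D$ and form a bipartite graph of maximum degree at most $D$. They therefore contain a matching of size at least $|H|-2\alpha|X|/D$. This size is at most $\mu$, so $|X|-2\mu\le|H|\le\mu+|X|/4$ and hence $|X|\le4\mu$. Now add the edges of $M$ that avoid $H$. There are at least $\mu-|H|$ of them, and they lie in $G_D$.
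\end{proof}

\begin{theorem}\label{thm:coarse}
For every $\theta\ge2$ there are $O(1+\log_\theta D)$-local weights $w_e\in[0,\theta]$ with
\[
\match(G_D)/6\le|w|\le4\theta\mu~.
\]
\end{theorem}

\begin{proof}
Start with $x^0_e=1/D$. Say that $e$ is \emph{blocked} in round $k$ if $x^k(v,e)>1$ for an endpoint $v$ of $e$. Set $x^{k+1}_e=x^k_e/\theta$ if $e$ is blocked, and $x^{k+1}_e=\theta x^k_e$ otherwise. Then $x^k$ is $k$-local and $x^k_e\le\theta$. Let $r=3(\lceil\log_\theta D\rceil+1)$ and let $w$ be the average of $x^0,\dots,x^{r-1}$.

The unblocked edges at $v$ have total weight at most $1$, as is seen by considering the earliest of them. Hence $x^{k+1}(v)\le\theta+x^k(v)/\theta$. By induction $x^k(v)\le2\theta$, and \eqref{eq:cover} gives the upper bound.

The weight of an edge $uv$ starts at $1/D$ and ends at no more than $\theta$. So its unblocked rounds outnumber its blocked rounds by at most $r/3$, and it is blocked at least $r/3$ times. Thus $w(u)+w(v)\ge1/3$. Summing over a maximum matching of $G_D$ gives the lower bound.
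\end{proof}

To get close to a factor $2$, we run a water-filling rule (cf.~\cite{KP}) on the reversed stream. Let $G'$ be a subgraph of $G_D$, and give each vertex a capacity $c_v\in[1,3]$. For real weights $x$ on $G'$, define
\[
(\Phi x)_e=\sum_{v\in e}\frac{x(v,e)}{c_v}~,\qquad
Q(x)=\langle x,\Phi x\rangle=\sum_v\frac1{2c_v}\Big(x(v)^2+\sum_{e\ni v}x_e^2\Big)~.
\]
Going from the last edge to the first, let $x^*_e$ be the least nonnegative number that makes $(\Phi x^*)_e\ge1$. Equality holds whenever $x^*_e>0$. Applying this to the earliest edge of positive weight at $v$ shows that $x^*(v)\le c_v$. Moreover, if $x^U$ is the restriction of $x^*$ to the edges inside a vertex set $U$, then
\begin{equation}\label{eq:water}
\frac{x^*(u)}{c_u}+\frac{x^*(v)}{c_v}\ge1\ \ \text{for all } uv\in G'~,\qquad Q(x^U)\le\langle x^U,\Phi x^*\rangle=|x^U|~.
\end{equation}

\begin{lemma}\label{lem:two}
If all capacities are $1$, then $\match(G')/2\le|x^*|\le\match(G')$.
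\end{lemma}

\begin{proof}
For the lower bound, sum the first part of \eqref{eq:water} over a maximum matching. For the upper bound, let $|U|=k\ge3$ and $X=|x^U|$. By \eqref{eq:water} and Cauchy--Schwarz,
\[
X\ge Q(x^U)\ge\frac{(2X)^2}{2k}+\frac{X^2}{\binom k2}=\frac{2X^2}{k-1}~.
\]
So $X\le(k-1)/2$, and $x^*$ lies in the matching polytope\footnote{By Edmonds' theorem \cite{Edmonds}, nonnegative weights are a convex combination of matchings if they total at most $1$ at each vertex and at most $(|U|-1)/2$ inside each odd set $U$. In a bipartite graph the first condition suffices.}.
\end{proof}

The weight $x^*_e$ can depend on very long chains of edges. However, $Q$ is positive definite, and this makes a multiplicative weights iteration approach $|x^*|$ quickly.

\begin{theorem}\label{thm:fine}
For $0<\epsilon\le1/3$ there are weights $w_e\in[0,6]$ that are $O(\epsilon^{-4}\log (2D))$-local in $G'$ and satisfy $|w|=|x^*|\pm O(\epsilon\mu)$.
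\end{theorem}

\begin{proof}
Let $\eta=\epsilon^2$ and $r=\lceil\eta^{-2}\ln(6D)\rceil$. Define
\[
x^0_e=1/D~,\qquad g^k=\one-\Phi x^k~,\qquad x^{k+1}_e=x^k_e(1+\eta g^k_e)~.
\]
Write $\avg$ for the average over $0\le k<r$, and let $w=\avg x^k$. These weights are $r$-local.

We claim that $x^k>0$ and $x^k(v)\le2c_v$ for all $k$ and $v$. If this holds for $k$, then $g^k_e\in[-3,1]$, so $x^{k+1}>0$. Also $\sum_{e\ni v}x^k_e\,x^k(v,e)\ge x^k(v)^2/2$, so
\[
x^{k+1}(v)\le(1+\eta)x^k(v)-\frac{\eta\,x^k(v)^2}{2c_v}~.
\]
The right side is increasing in $x^k(v)$ on $[0,2c_v]$ and equals $2c_v$ at the right endpoint. This proves the claim. By \eqref{eq:cover}, $|x^k|\le12\mu$ and $|x^*|\le6\mu$.

Since $|x^{k+1}|-|x^k|=\eta\langle x^k,g^k\rangle$, we have
\begin{equation}\label{eq:tele}
\avg\big(|x^k|-Q(x^k)\big)=\avg\langle x^k,g^k\rangle=\pm O(\eta\mu)~.
\end{equation}
Since $\ln(1+t)\ge t-t^2$ for $t\ge-1/2$, we have $\ln(6D)\ge\ln(x^r_e/x^0_e)\ge r(\eta\avg g^k_e-9\eta^2)$. Therefore $\avg g^k_e\le10\eta$ for every edge $e$. The vector $g^*=\one-\Phi x^*$ satisfies $g^*\le0$ and $\langle x^*,g^*\rangle=0$. Hence
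\[
\avg Q(x^k-x^*)=\avg\langle x^k-x^*,g^*-g^k\rangle\le\avg\langle x^*,g^k\rangle-\avg\langle x^k,g^k\rangle\le O(\eta\mu)~.
\]
As $\sqrt Q$ is a norm,
\[
|Q(x^k)-Q(x^*)|\le Q(x^k-x^*)+2\sqrt{Q(x^*)\,Q(x^k-x^*)}~.
\]
Averaging, and using $Q(x^*)=|x^*|\le6\mu$, gives $\avg Q(x^k)=|x^*|\pm O(\sqrt\eta\,\mu)$. The theorem now follows from \eqref{eq:tele}.
\end{proof}

\subsection{A Quasi-Polynomial Space Algorithm}
The algorithm in Figure~\ref{fig:alg} estimates the total of any $r$-local weights. As in \cite{MV}, it samples edges, drops those that leave $G_D$, and halves the sampling rate whenever the sample becomes too large. The difference is that each sampled edge grows a tree of later edges.

\begin{figure}[t]
\begin{center}
\fbox{\begin{minipage}{6.1in}
\noindent{\bf Algorithm 1: {\sc Summing Local Weights}}
\begin{enumerate}
\item Set $i\leftarrow0$ and $\Gamma\leftarrow C\epsilon^{-2}D^4\log n$, where $C$ is a large constant.
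\item When an edge $f$ arrives:
\begin{enumerate}
\item Consider each existing tree node $e$ of depth at most $r$ that shares an endpoint $v$ with $f$. If $e$ has fewer than $D$ children via $v$, add $f$, with its arrival time, as a child via $v$.
\item Discard each tree whose root has $D$ children via one endpoint.
\item Give $f$ a random level, which is at least $j$ with probability $2^{-j}$ for $j\ge0$. If the level is at least $i$, start a tree with root $f$.
\item While there are more than $\Gamma$ trees, increment $i$ and discard the trees whose root has level below $i$.
\end{enumerate}
\item Return $2^i\sum_e w_e$, where $e$ ranges over the roots.
\end{enumerate}
\end{minipage}}
\end{center}
\caption{{\sc Summing Local Weights} Algorithm.}\label{fig:alg}
\end{figure}

\begin{theorem}\label{thm:alg}
For $r$-local weights $w_e\in[0,D]$ and $0<\epsilon<1$, Algorithm~1 uses $\epsilon^{-2}(2D)^{r+O(1)}\log^2n$ space and returns $|w|\pm\epsilon\mu$ with high probability.
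\end{theorem}

\begin{proof}
A tree has at most $(2D)^{r+2}$ nodes, which gives the space bound. A node of depth at most $r$ is an edge of $G_D$ exactly when it ends with fewer than $D$ children via each endpoint. In that case its children are all the later edges adjacent to it. So each tree determines the weight of its root.

At any time, the roots are the edges of level at least $i$ in the graph $G_D$ of the current prefix. That graph has at most $2D\mu$ edges. Let $k\ge0$ be the least integer with $2D\mu/2^k\le\Gamma/2$. By the Chernoff bound and a union bound over prefixes, with high probability $i$ never exceeds $k$.

If $i=0$ at the end, the output is exact. Now fix $1\le j\le k$. The sum of $w_e/D$ over the edges of $G_D$ of level at least $j$ has mean at most $m_j=2D\mu/2^j$, and $m_j>\Gamma/4$. So it deviates from its mean by more than $\epsilon m_j/(2D^2)=\epsilon\mu/(2^jD)$ with probability at most $2\exp(-\epsilon^2\Gamma/(48D^4))$. A union bound over $j$ completes the proof.
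\end{proof}

\begin{corollary}\label{cor:upper}
For $2+\epsilon\le K\le\alpha$, there is a $K$-approximation that uses $\alpha^{O_\epsilon(\log\alpha/\log K)}\log^2n$ space.
\end{corollary}

\begin{proof}
If $K<200$, take $D=\Theta(\alpha/\epsilon)$ and $G'=G_D$, and combine Lemmas~\ref{lem:sparse} and~\ref{lem:two} with Theorems~\ref{thm:fine} and~\ref{thm:alg}, rescaling $\epsilon$ by a constant. If $K\ge200$, use Theorem~\ref{thm:coarse} with $D=16\alpha$ and $\theta=K/100$, so that $\mu/12\le|w|\le4\theta\mu$. Estimating $|w|$ to within $\mu/24$ gives the factor $96\theta+1\le K$.
\end{proof}

\subsection{A Better Factor than Greedy}
The trees do not depend on the weights, so $G'$ and the capacities can be chosen after the stream has ended. This lets us evaluate, in one pass, a version of the two-stage estimator used for dynamic graphs in \cite{Behnezhad,BKSW}.

\begin{theorem}
One pass and $n+2^{O(\log^2(2\alpha))}\log^2n$ space suffice for a $1.89$-approximation, and for a $1.71$-approximation if $G$ is bipartite.
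\end{theorem}

\begin{proof}
Let $\epsilon$ be a small constant and $D=\lceil8\alpha/\epsilon\rceil$. Alongside Algorithm~1, store the vertex set $A$ of the greedy maximal matching $M$ of $G$. Let $G'$ consist of the edges of $G_D$ with exactly one endpoint in $A$. Use capacity $1$ on $A$ and capacity $\beta=1+\sqrt2$ elsewhere. Then $y=(1-1/\beta)\one_M+x^*/\beta$ totals at most $1$ at each vertex. The set $A$ does not depend on the random choices, so Theorems~\ref{thm:fine} and~\ref{thm:alg} give $|y|\pm O(\epsilon\mu)$.

Let $\mu'=\match(G_D)\ge(1-\epsilon)\mu$. Every edge meets $A$, and $|A|=2|M|$. So a maximum matching of $G_D$ has at least $2(\mu'-|M|)$ edges in $G'$. Summing \eqref{eq:water} over them gives $(1+1/\beta)|x^*|\ge2(\mu'-|M|)$, and hence
\[
|y|\ge\Big(1-\frac1\beta\Big)|M|+\frac2{\beta+1}(\mu'-|M|)=(2-\sqrt2)\mu'~.
\]
If $G$ is bipartite then $|y|\le\mu$, and $1/(2-\sqrt2)<1.71$.

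For general $G$, we show that $y/1.102$ lies in the matching polytope. This suffices because $1.102/(2-\sqrt2)<1.89$. Consider an odd set $U$ with $a$ vertices in $A$ and $a'$ outside $A$, where $a+a'\ge3$. Its constraint is immediate if $aa'=0$. Otherwise $t=a'+a/\beta$ is at least $1+2/\beta$. With $X=|x^U|$, \eqref{eq:water} and Cauchy--Schwarz give $X\ge X^2(t+\sqrt2)/(2aa')$. Therefore
\[
\frac X\beta\le\frac{t^2}{2(t+\sqrt2)}=\frac t2-\frac t{\sqrt2\,t+2}\le\frac t2-0.398~.
\]
So the weight of $y$ inside $U$ is at most $(1-1/\beta)a/2+X/\beta\le|U|/2-0.398\le1.102\,(|U|-1)/2$.
\end{proof}

\subsection{A Hard Distribution}
We turn to the lower bound. Let $\lambda$ be an integer exceeding a large absolute constant, and let $R\ge30$ be a multiple of $10$. Set
\[
d=\lambda^{2R}~,\qquad s=d^{R/10}~,\qquad N=s^{50}~.
\]
All constants in this subsection and the next two are absolute. We will show that space $s$ cannot distinguish two cases, $b=0$ and $b=1$, whose matching sizes differ by a factor $\Omega(\lambda)$.

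The idea is as follows. A $1/\lambda$ fraction of the vertices are hubs, and the hubs cover all edges when $b=0$. Padding all degrees to a common value, using edges to other hubs, hides this for one more step of exploration. We pad $R$ times. Fresh hubs for each padding would cost a factor $R$ in the gap, so we reuse the same hubs, moving them to deeper paddings as time passes. An algorithm that meets a vertex has by then missed the edges that would quickly reveal it to be a hub. Finally, we add decoys, so that a step of exploration is useful only with probability $O(1/d)$.

\subsubsection*{Types and kernels}
A \emph{type} is an element of $\Sigma=\{0,1\}^{2R}\times\{\text{hub},\text{plain}\}$, and its first component is its \emph{address}. Let $\nu$ be the distribution with a uniform address and, independently, probability $1/\lambda$ of being a hub. A \emph{kernel} is a symmetric function $W:\Sigma^2\to[0,\infty)$. It acts on functions by $(Wf)(a)=\E_{a'\sim\nu}[W(a,a')f(a')]$, and we call $W\one$ its \emph{degree function}.

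A \emph{phase} is a string $\tau\in\{0,1\}^{2R}$ with at least $R$ zeros. Phases are ordered lexicographically, and there are between $4^R/2$ and $4^R$ of them. Fix a phase $\tau$. For $1\le j\le R$, let $\sigma_j$ be the part of $\tau$ before its $j$th zero, and define
\begin{align*}
X_j^\tau&=\{\text{types whose address begins with }\sigma_j0\}~,\\
H_j^\tau&=\{\text{hub types whose address begins with }\sigma_j1\}~.
\end{align*}
Let $X^\tau_0=\Sigma$. Omitting the superscript, $X_j$ and $H_j$ are disjoint subsets of $X_{j-1}$, and $\nu(H_j)=\nu(X_j)/\lambda$.

We define kernels $W_R,\dots,W_0$ in turn. The kernel $W_R$ is supported on the two types $(\tau,\text{plain})$ and $(\tau,\text{hub})$. In this order, its matrix is
\[
4^R\begin{pmatrix}0&\lambda-1\\ \lambda-1&0\end{pmatrix}\ \text{ if }b=0~,\qquad
4^R\begin{pmatrix}1&0\\0&(\lambda-1)^2\end{pmatrix}\ \text{ if }b=1~.
\]
In both cases the two degrees are $(\lambda-1)/\lambda$ and $(\lambda-1)^2/\lambda$. Let $D_j=\lambda^{R-j+1}$. For $j=R,\dots,1$, obtain $W_{j-1}$ from $W_j$ by setting
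\[
W_{j-1}(a,h)=W_{j-1}(h,a)=\frac{D_j-(W_j\one)(a)}{\nu(H_j)}\qquad\text{for }a\in X_j,\ h\in H_j~.
\]
This step gives degree exactly $D_j$ to each type in $X_j$, and degree at most $\lambda D_j=D_{j-1}$ to each type in $H_j$. So, by induction, $W_j$ is nonnegative, is supported on $X_j\times X_j$, and has degrees at most $D_j$. The added entries do not depend on $b$.

Let $W^{b,\tau}=W_0$. Its entries are at most $4^R\lambda^{R+1}\le d$, and $W^{0,\tau}$ vanishes on all pairs of plain types.

\begin{lemma}\label{lem:kernel}
Let $\tau\le\tau'$ be phases, let $0\le j<R$, and let $f$ be constant on $X_j^{\tau'}$. Then $W^{0,\tau'}f=W^{1,\tau'}f$, and this function is constant on $X^\tau_{j+1}$.
\end{lemma}

\begin{proof}
The two kernels have the same degree function, and they differ only on pairs of types with address $\tau'$, where $f$ is constant. This gives the equality. Let $\sigma$ be the prefix of $\tau$ that defines $X^\tau_{j+1}$.

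Suppose first that $\sigma$ is a prefix of $\tau'$, so that $X^\tau_{j+1}=X^{\tau'}_{j+1}$. In the construction for $\tau'$, a type $a$ in this set has $(W_i\one)(a)=D_{i+1}$ for every $i\le j$. If $f_0$ is the value of $f$ on $X^{\tau'}_j$, then
\[
(W^{b,\tau'}f)(a)=D_{j+1}f_0+\sum_{i=1}^j(D_i-D_{i+1})\,\E_\nu[f\mid H_i^{\tau'}]~,
\]
which does not depend on $a$.

Otherwise, since $\tau\le\tau'$, the string $\tau'$ has a $1$ in the first position where it differs from $\sigma$. So no type in $X^\tau_{j+1}$ has address $\tau'$ or lies in any $H_i^{\tau'}$. Also, each $X_i^{\tau'}$ contains either all of $X^\tau_{j+1}$ or none of it. The types in $X^\tau_{j+1}$ therefore have identical rows at every step of the construction of $W^{b,\tau'}$.
\end{proof}

\subsubsection*{Decoys and samples}
Add a \emph{decoy} type $\star$, and call the types in $\Sigma$ \emph{real}. Let $\pi$ be the distribution that gives $\star$ with probability $1-1/d$, and otherwise draws from $\nu$. Define a symmetric function $P=P^{b,\tau}$ on pairs of types as follows. On real types, $P=W^{b,\tau}/d$. Then choose $P(a,\star)$ for each real $a$, and finally $P(\star,\star)$, so that every row of $P$ has mean $1/2$ under $\pi$. The real types contribute between $0$ and $1/d$ to each mean, so all entries lie in $[0,1]$. Note that $P(a,\star)$ is a fixed affine function of $(W^{b,\tau}\one)(a)$. In particular, no entry involving $\star$ depends on $b$. The function $\psi=\psi^{b,\tau}=2P-1$ satisfies
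\begin{equation}\label{eq:zero}
|\psi|\le1~,\qquad \E_{a'\sim\pi}\,\psi(a,a')=0\quad\text{for every type }a~.
\end{equation}

There are $N$ left \emph{sites} and $N$ right sites. Each site $v$ has an independent type $\xi_v\sim\pi$. Let $z_v=1$ if $\xi_v$ is real, and $z_v=0$ otherwise. A \emph{sample} of phase $\tau$ is a triple $(u,v,y)$, where $u$ and $v$ are uniform left and right sites, and the sign $y$ is $+1$ with probability $P^{b,\tau}(\xi_u,\xi_v)$ and $-1$ otherwise. Given $\xi$, its density with respect to the uniform distribution on triples is $1+y\,\psi^{b,\tau}(\xi_u,\xi_v)$. An \emph{epoch} consists of $d^2N$ samples from each phase in increasing order, all independent given $\xi$. Its length is $m\le4^Rd^2N\le sN$.

Regard a sample as an edge between its sites, whatever its sign. An \emph{increasing forest} is a rooted forest $F$ of samples in which phases never decrease along a downward path. Define
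\[
L^b_F(\xi)=\prod_{(u,v,y)\in F}\big(1+y\,\psi^{b,\tau}(\xi_u,\xi_v)\big)~,
\]
where $\tau$ is the phase of the sample in question. Say that $z$ is \emph{deep} for $F$ if $F$ has a downward path of $R+1$ real sites.

\begin{lemma}\label{lem:forest}
If $F$ is an increasing forest and $z$ is not deep for $F$, then $\E[L^0_F\mid z]=\E[L^1_F\mid z]$.
\end{lemma}

\begin{proof}
Given $z$, the real sites have independent types with law $\nu$. For a real site $v$, let $j(v)\le R$ be the largest number of sites on a downward path of real sites starting at $v$. Multiply the factors of $L_F^b$ for all edges whose upper end lies on some downward path of real sites starting at $v$. Let $f_v(a)$ be the expectation of this product given $z$ and $\xi_v=a$.

We claim that $f_v$ does not depend on $b$, and that it is constant on $X^\tau_{j(v)}$ whenever the phase $\tau$ is no later than the phases of the edges from $v$ to its children. The function $f_v$ is a product of one term for each child $u$. Let the edge to $u$ have phase $\tau'$ and sign $y$. If $u$ is a decoy, its term is an affine function of $W^{b,\tau'}\one$, and Lemma~\ref{lem:kernel} applies with $j=0$. If $u$ is real, its term is
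\[
(1-y)\,\E_\nu f_u+(2y/d)\,W^{b,\tau'}f_u~.
\]
By induction, $f_u$ does not depend on $b$ and is constant on $X^{\tau'}_{j(u)}$. So Lemma~\ref{lem:kernel} applies with $j=j(u)<j(v)$. This proves the claim.

Now $\E[L_F^b\mid z]$ is the product of the factors of the edges between decoys, and of a term $\E_\nu[f_vg_v]$ for each real site $v$ without a real parent. Here $g_v$ is the factor of the edge to the parent of $v$, or $1$ if $v$ is a root. None of these depends on $b$.
\end{proof}

\subsection{A Simulation Theorem}
We next show that an algorithm with space $s$ learns little more from an epoch than a small increasing forest. As in \cite{KKS}, we cut the stream into batches that are too sparse to contain cycles. We then apply the density-restoring partition of G\"o\"os et al.~\cite{GPW}. Similar decompositions have been used to handle advice \cite{CDGS} and to prove stream lower bounds \cite{FMW}.

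\begin{lemma}[cf.~\cite{GPW}]\label{lem:cells}
Let $\U$ be a product distribution with full support on a finite product set, let $\phi$ be a function on this set with at most $2^s$ values, and let $\rho>1$. Apart from a \emph{waste} set of measure at most $2^{-2s}$, the set can be partitioned into \emph{cells}. Each cell $A$ has a set $I$ of \emph{fixed} coordinates such that:
\begin{enumerate}
\item On $A$, the function $\phi$ is constant and $\omega_I$ takes a single value $a_I$.
\item $\rho^{|I|}\le2^{3s}$ and $\U(A\mid\omega_I=a_I)\ge2^{-3s}$.
\item $\U(\omega_{I'}=a\mid A)\le\rho^{|I'|}\,\U(\omega_{I'}=a)$ for every $I'$ disjoint from $I$ and every $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Treat each fiber of $\phi$ separately. While its remaining part $Y$ has measure at least $2^{-3s}$, choose a maximal set $I$ for which some $a_I$ satisfies $\U(\omega_I=a_I\mid Y)\ge\rho^{|I|}\U(\omega_I=a_I)$. The empty set qualifies, so such a set exists. Remove the cell $A=Y\cap\{\omega_I=a_I\}$. Maximality gives (3), and (2) follows from $1\ge\U(A\mid\omega_I=a_I)\ge\rho^{|I|}\U(Y)$.
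\end{proof}

A \emph{batch} consists of $B=N/s^6$ consecutive samples $(u_t,v_t,y_t)$ of one phase. An epoch is divided into $T\le s^7$ batches. From now on, $\U$ is the uniform distribution on batches, with one coordinate for each sample. The next lemma says that the unfixed samples of a cell carry almost no information about the types.

\begin{lemma}\label{lem:smooth}
Let $A$ be a cell of batches given by Lemma~\ref{lem:cells} with $\rho=2$. For $\psi=\psi^{b,\tau}$, define
\[
f_A(\xi)=\E_\U\Big[\prod_{t\notin I}\big(1+y_t\psi(\xi_{u_t},\xi_{v_t})\big)\ \Big|\ A\Big]~.
\]
Then $\|f_A-1\|_p=O(s^{-8})$ for $p=2s^2$, where the norm is over independent types with law $\pi$.
\end{lemma}

\begin{proof}
Expanding the product gives $f_A-1=\sum g_{I'}$, summed over nonempty $I'$ disjoint from $I$, where
\[
g_{I'}(\xi)=\E_\U\Big[\prod_{t\in I'}y_t\psi(\xi_{u_t},\xi_{v_t})\ \Big|\ A\Big]~.
\]

First let $|I'|=k\ge2$. Write $g_{I'}^p$ as an expectation over $p$ independent batches from $A$. This involves $\ell=kp$ samples, whose joint distribution is at most $2^\ell$ times uniform by (3). By \eqref{eq:zero}, the expectation over $\xi$ vanishes if some site occurs exactly once among these samples. Otherwise it is at most $1$, and on each side at least $\ell/2$ of the $\ell$ sites repeat an earlier one. For uniform samples, this has probability at most $2^\ell(\ell/N)^{\ell/2}$ on each side. Hence $\E g_{I'}^p\le(8\ell/N)^\ell$, that is, $\|g_{I'}\|_p\le(8kp/N)^k$. The terms with $k\ge2$ therefore have total norm at most
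\[
\sum_{k\ge2}\binom Bk\Big(\frac{8kp}N\Big)^k\le\sum_{k\ge2}\Big(\frac{8epB}N\Big)^k=O(s^{-8})~.
\]

The terms with $k=1$ add up to $g(\xi)=\sum_{u,v}\gamma_{uv}\psi(\xi_u,\xi_v)$, where
\[
\gamma_{uv}=\sum_{t\notin I}\E_\U\big[y_t\one[(u_t,v_t)=(u,v)]\ \big|\ A\big]~.
\]
By (3), $|\gamma_{uv}|\le2B/N^2\le2/N$. Also $\sum|\gamma_{uv}|=\E_\U[Z\mid A]$ for $Z=\sum_{t\notin I}y_t\sgn(\gamma_{u_tv_t})$, where $\sgn(0)=1$. Conditioned only on the fixed samples, $Z$ is a sum of at most $B$ independent uniform signs. So (2) and Jensen's inequality give $\exp(\vartheta\,\E_\U[Z\mid A])\le2^{3s}\exp(\vartheta^2B/2)$ for all $\vartheta>0$. Thus $\sum|\gamma_{uv}|=O(\sqrt{sB})$, and $\sum\gamma_{uv}^2=O(\sqrt{sB}/N)=O(s^{-27})$.

By symmetrization and Khintchine's inequality, $\|\sum Y_i\|_p^2\le4p\sum\|Y_i\|_p^2$ whenever the $Y_i$ are independent with mean zero, possibly after conditioning. Apply this to the sum over $u$, given the types on the right. Then, for each $u$, apply it to the sum over $v$, given $\xi_u$. We obtain $\|g\|_p^2\le16p^2\sum\gamma_{uv}^2=O(s^{-23})$.
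\end{proof}

\begin{theorem}\label{thm:epoch}
Consider a deterministic procedure with $2^s$ states. Its initial state is an arbitrary function of $z$. It then reads one epoch, updating its state as a function of each sample and its position. The joint distributions of $z$ and the final state for $b=0$ and for $b=1$ have total variation distance $O(1/s)$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:cells} with $\rho=1+s^{-9}$ to the law of $z$ and the map giving the initial state. Each resulting cell fixes at most $3s^{10}$ sites. For each batch position and each state, apply the lemma with $\rho=2$ to $\U$ and the map giving the state after that batch. Each resulting cell fixes at most $3s$ samples.

A run that avoids the waste sets has a \emph{transcript} $\mathbf A=(A_0,A_1,\dots,A_T)$. Here $A_0$ is the cell containing $z$, and $A_i$ is the cell containing batch $i$ in the partition for the current state. The transcript determines the final state. Let $S$ be the set of sites fixed by $A_0$, and let $F$ be the collection of samples fixed by $A_1,\dots,A_T$. Then $|F|\le3s^8$. Call the transcript \emph{orderly} if $F$ can be rooted as an increasing forest in which no site of $S$ has a parent, and fix one such rooting for each orderly transcript.

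\smallskip\noindent\emph{Most transcripts are orderly.} Before a given batch, call a site \emph{old} if it lies in $S$ or in a sample fixed earlier. There are at most $9s^{10}$ old sites. The site pairs in the batch are uniform and independent of the past. The expected number of cycles among them, counting double edges, is at most $\sum_{j\ge1}(B/N)^{2j}=O(s^{-12})$. The expected number of paths joining two old sites is at most $81s^{20}\sum_{j\ge1}(B/N)^j/N=O(s^{-36})$. So with probability $1-O(s^{-5})$, neither occurs in any batch. In that case, the samples fixed in a batch form trees containing at most one old site each. Hang each tree from its old site, or root it arbitrarily if it has none. This preserves an increasing forest in which no site of $S$ has a parent.

It remains to consider waste. Averaging over $\xi$ and removing leaves using \eqref{eq:zero} shows that each acyclic value $\omega$ of a batch has probability exactly $\U(\omega)$. So a batch is acyclic and in the waste set of one of the $2^s$ states with probability at most $2^{-s}$. Also $z$ is in its waste set with probability at most $2^{-2s}$. Hence the run has an orderly transcript with probability $1-O(1/s)$.

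\smallskip\noindent\emph{Only the fixed samples matter.} By Lemma~\ref{lem:cells}(2), a cell of batches has measure at least $(4N^2)^{-3s}$. So there are at most $T2^s(4N^2)^{3s}=2^{O(s\log s)}$ such cells in all. Call $\xi$ \emph{typical} if $|f_A(\xi)-1|\le2\|f_A-1\|_p$ for every one of them. By Markov's inequality, each of these conditions fails with probability at most $2^{-p}=2^{-2s^2}$. So $\xi$ is typical with probability $1-O(1/s)$.

For orderly $\mathbf A$, define
\[
\mathbb I_b(\xi,\mathbf A)=\pi(\xi)\,\one[z\in A_0]\,L^b_F(\xi)\prod_{i=1}^T\U(A_i)~,
\]
where $\pi(\xi)=\prod_v\pi(\xi_v)$. The batches are independent given $\xi$, so the true probability of $(\xi,\mathbf A)$ is $\mathbb P_b(\xi,\mathbf A)=\mathbb I_b(\xi,\mathbf A)\prod_{i=1}^Tf_{A_i}(\xi)$. By Lemma~\ref{lem:smooth} and $T\le s^7$,
\begin{equation}\label{eq:dominate}
\mathbb P_b(\xi,\mathbf A)\le(1+O(1/s))\,\mathbb I_b(\xi,\mathbf A)\qquad\text{for typical $\xi$ and orderly $\mathbf A$.}
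\end{equation}

\smallskip\noindent\emph{The forest is rarely deep.} Fix an orderly transcript, and let $\E'$ denote expectation conditioned only on the values $z_S$ fixed by $A_0$. The forest $F$ touches at most $6s^8$ sites. By Lemma~\ref{lem:cells}(3), any nonnegative function $g$ of their types satisfies
\begin{equation}\label{eq:advice}
\E[g\mid z\in A_0]\le(1+s^{-9})^{6s^8}\E'g=(1+O(1/s))\,\E'g~.
\end{equation}
Under $\E'$ the types are independent, and every site with a parent has law $\pi$. So by \eqref{eq:zero}, $L_F^b$ is a probability density. It describes a process that generates the types from the roots downward. In this process a child is real with probability at most $2/d$, whatever the type of its parent. A downward path of $R+1$ sites is determined by its last edge. Hence
\[
\E'L_F^b=1~,\qquad\E'\big[L^b_F\,\one[z\text{ is deep for }F]\big]\le|F|(2/d)^R\le3s^8\cdot2^R/s^{10}\le3/s~.
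\]
For each $A_0$, the products $\prod_i\U(A_i)$ sum to at most $1$, since they are the probabilities of the transcripts when the batches are uniform. Together with \eqref{eq:advice}, this shows that $\mathbb I_b$ has total mass at most $1+O(1/s)$, and that it gives mass $O(1/s)$ to the event that $z$ is deep for $F$.

\smallskip\noindent\emph{Comparing the two cases.} Restrict $\mathbb I_b$ to the event that $z$ is not deep for $F$, and take the marginal on $(z,\mathbf A)$. By Lemma~\ref{lem:forest}, the result is the same measure $\mathbb I$ for both values of $b$. By \eqref{eq:dominate} and the bounds above, with probability $1-O(1/s)$ the transcript is orderly, $\xi$ is typical, and $z$ is not deep. On this event the law of $(z,\mathbf A)$ is dominated by $(1+O(1/s))\,\mathbb I$, which has mass at most $1+O(1/s)$. So for each $b$, the law of $(z,\mathbf A)$ is within $\ell_1$ distance $O(1/s)$ of $\mathbb I$.
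\end{proof}

\subsection{A Tight Lower Bound}
Within one epoch, the decoys have a large matching whatever the value of $b$. To make it negligible, we run many epochs that share the same decoy vertices.

\begin{theorem}\label{thm:lower}
If $K<\lambda/150$, then no one-pass algorithm with space $s$ gives a $K$-approximation on all simple bipartite graphs with $\lambda^{21R^2}$ vertices and maximum degree at most $\lambda^{9R}$.
\end{theorem}

\begin{proof}
Draw $z$ once. Then run $J=\lambda d$ epochs, each with fresh samples and fresh types from $\nu$ for the real sites. Each site $v$ owns the vertices $(v,i)$ for $i\in\mathbb Z_J$, and has an independent uniform offset $o_v\in\mathbb Z_J$. In epoch $j$, it is represented by the vertex $(v,o_v+jz_v)$. Thus a decoy always uses the same vertex, while a real site uses a new vertex in every epoch. Each sample with sign $+1$ contributes an edge between the representatives of its sites.

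This defines a bipartite multigraph. We check three properties, each of which holds with probability at least $0.99$ because $\lambda$ is large.

First, each site occurs in $Jm/N\le d^4$ samples in expectation. Since $\ln N=5R\ln d\le d^2$, the Chernoff bound shows that all degrees are at most $2d^4\le\lambda^{9R}$.

Second, if $b=0$ in every epoch, there is a vertex cover of size $5N$. No edge joins two plain sites. The decoys use at most $2N$ vertices. By the Chernoff bound, each epoch has at most $3N/(\lambda d)$ hub sites, and these use at most $3N$ vertices in all.

Third, if $b=1$ in every epoch, there is a matching of size at least $\lambda N/30$. Let $k=N/(4^Rd)$ and $m'=d^2N$. By the Chernoff bound, for every epoch and phase $\tau$, each side has between $0.9k$ and $1.1k$ sites of type $(\tau,\text{plain})$. A sample of that phase joins a given left--right pair of these sites with probability $4^R/(dN^2)=1/(km')$. So the expected number of such edges that meet no other such edge is at least $0.81k(1-2.2/m')^{m'}\ge0.08k$. Changing one sample changes the maximum matching among these edges by at most $1$. By the bounded differences inequality, they contain a matching of size at least $0.07k$, except with probability $\exp(-\Omega(N/d^5))$. The matchings for different epochs and phases are vertex-disjoint, and their total size is at least $J\cdot(4^R/2)\cdot0.07k\ge\lambda N/30$.

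To make the graph simple, let $q=Jm$ and replace each vertex by $q$ copies indexed by $\mathbb Z_q$. If the $t$th sample overall contributes an edge, insert instead the $q$ edges that join copy $i$ of its left end to copy $i+t$ of its right end. Different samples use different shifts, so no edge is repeated. The degrees are unchanged, and the cover and the matching above both grow by a factor $q$. There are $2NJq\le2N^2d^6\le s^{105}=\lambda^{21R^2}$ vertices, and we add isolated ones as needed.

A $K$-approximation algorithm, which we stop if it exceeds space $s$, therefore gives a test whose acceptance probabilities in the two cases differ by at least $1/4$. We now switch $b$ from $0$ to $1$ in one epoch at a time. Consider the switch in epoch $j$, and fix the following random choices, all of which are independent of $z$ and of the types and samples of epoch $j$:
\begin{itemize}
\item the coins of the algorithm;
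\item the values $o_v+jz_v$, which are uniform whatever $z$ is;
\item for every other epoch, a draw from $\nu$ for each site (used if the site is real), the site pairs of the samples, and uniform numbers in $[0,1]$ that decide their signs.
\end{itemize}
The edges of the other epochs are now a function of $z$. The edges inserted for a sample of epoch $j$ are a function of that sample and its position. So the memory before epoch $j$ is a function of $z$, and the output is a function of $z$ and the memory after epoch $j$. By Theorem~\ref{thm:epoch}, the switch changes the acceptance probability by $O(1/s)$. All the switches together change it by $O(J/s)=O(1/d)<1/4$, a contradiction.
\end{proof}

It remains to choose the parameters. Suppose that $2\le K\le\alpha^c$ and $\alpha\le n$, where $c$ is a small absolute constant. Let $\lambda=\lceil C_0K\rceil$ for a large absolute constant $C_0$, so that $\log\lambda=O(\log K)$. Let $R$ be the largest multiple of $10$ with $\lambda^{9R}\le\alpha$ and $\lambda^{21R^2}\le n$. Since $c$ is small, $R\ge30$. By maximality, either $\lambda^{18R}>\alpha$ or $\lambda^{84R^2}>n$. Hence
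\[
\log s=\frac{R^2\log\lambda}5=\Omega\Big(\min\Big\{\frac{\log^2\alpha}{\log K},\ \log n\Big\}\Big)~.
\]
The arboricity of a graph is at most its maximum degree, so Theorem~\ref{thm:lower} applies after padding with isolated vertices. Combining this with Corollary~\ref{cor:upper} and the greedy algorithm gives our main result.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$, and for every $\epsilon>0$ a constant $C$, with the following property. Let $2+\epsilon\le K\le\alpha^c$ and $\alpha\le n$, and let
\[
\Lambda=\min\big\{n,\ \alpha^{\log\alpha/\log K}\big\}~.
\]
For $n$-vertex graphs of arboricity at most $\alpha$, a $K$-approximation of the maximum matching size can be computed with high probability in one pass over an insertion-only stream using $\Lambda^{C}\log^2n$ space. Every one-pass algorithm that computes a $K$-approximation with probability $2/3$ requires $\Lambda^{c}$ space, even on bipartite graphs of maximum degree at most $\alpha$.
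\end{theorem}

\begin{thebibliography}{99}

\bibitem{AJX}
Sepehr Assadi, Max Jiang, and Mars Xiang.
\newblock Semi-streaming matching in a single pass II: Greedy is optimal.
\newblock arXiv:2607.14656, 2026.

\bibitem{AKL}
Sepehr Assadi, Sanjeev Khanna, and Yang Li.
\newblock On estimating maximum matching size in graph streams.
\newblock In {\em SODA}, 2017.

\bibitem{ABGS}
Amir Azarmehr, Soheil Behnezhad, Alma Ghafari, and Madhu Sudan.
\newblock Lower bounds for non-adaptive local computation algorithms.
\newblock arXiv:2505.00915, 2025.

\bibitem{Behnezhad}
Soheil Behnezhad.
\newblock Dynamic algorithms for maximum matching size.
\newblock In {\em SODA}, 2023.

\bibitem{BKSW}
Sayan Bhattacharya, Peter Kiss, Thatchaphol Saranurak, and David Wajc.
\newblock Dynamic matching with better-than-2 approximation in polylogarithmic update time.
\newblock In {\em SODA}, 2023.

\bibitem{BS}
Marc Bury and Chris Schwiegelshohn.
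\newblock Sublinear estimation of weighted matchings in dynamic data streams.
\newblock In {\em ESA}, 2015.

\bibitem{CDGS}
Sandro Coretti, Yevgeniy Dodis, Siyao Guo, and John Steinberger.
\newblock Random oracles and non-uniformity.
\newblock In {\em EUROCRYPT}, 2018.

\bibitem{CJMM}
Graham Cormode, Hossein Jowhari, Morteza Monemizadeh, and S.~Muthukrishnan.
\newblock The sparse awakens: Streaming algorithms for matching size estimation in sparse graphs.
\newblock In {\em ESA}, 2017.

\bibitem{Edmonds}
Jack Edmonds.
\newblock Maximum matching and a polyhedron with 0,1-vertices.
\newblock {\em Journal of Research of the National Bureau of Standards}, 69:125--130, 1965.

\bibitem{EHLMO}
Hossein Esfandiari, MohammadTaghi Hajiaghayi, Vahid Liaghat, Morteza Monemizadeh, and Krzysztof Onak.
\newblock Streaming algorithms for estimating the matching size in planar graphs and beyond.
\newblock In {\em SODA}, 2015.

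\bibitem{FHM}
Alireza Farhadi, Mohammad Hajiaghayi, and Morteza Monemizadeh.
\newblock Constant-factor matching-size estimation in random-order streams.
\newblock arXiv:2611.21294, 2026.

\bibitem{FMW}
Yumou Fei, Dor Minzer, and Shuo Wang.
\newblock Multi-pass streaming lower bounds for approximating Max-Cut.
\newblock In {\em FOCS}, 2025.

\bibitem{GPW}
Mika G\"o\"os, Toniann Pitassi, and Thomas Watson.
\newblock Query-to-communication lifting for BPP.
\newblock In {\em FOCS}, 2017.

\bibitem{Jowhari}
Hossein Jowhari.
\newblock An estimator for matching size in low arboricity graphs with two applications.
\newblock arXiv:2011.11706, 2020.

\bibitem{KP}
Bala Kalyanasundaram and Kirk Pruhs.
\newblock An optimal deterministic algorithm for online $b$-matching.
\newblock {\em Theoretical Computer Science}, 233:319--325, 2000.

\bibitem{KKS}
Michael Kapralov, Sanjeev Khanna, and Madhu Sudan.
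\newblock Streaming lower bounds for approximating MAX-CUT.
\newblock In {\em SODA}, 2015.

\bibitem{KMNT}
Michael Kapralov, Slobodan Mitrovi\'c, Ashkan Norouzi-Fard, and Jakab Tardos.
\newblock Space efficient approximation to maximum matching size from uniform edge samples.
\newblock In {\em SODA}, 2020.

\bibitem{KMW}
Fabian Kuhn, Thomas Moscibroda, and Roger Wattenhofer.
\newblock Local computation: Lower and upper bounds.
\newblock {\em Journal of the ACM}, 63(2):17:1--17:44, 2016.

\bibitem{McGregor26}
Andrew McGregor.
\newblock Maximum matching size for bounded arboricity graphs in the dynamic graph stream model using $\tilde O(n^{2/3})$ space.
\newblock arXiv:2609.19136, 2026.

\bibitem{MV}
Andrew McGregor and Sofya Vorotnikova.
\newblock A note on logarithmic space stream algorithms for matchings in low arboricity graphs.
\newblock arXiv:1612.02531, 2016.

\bibitem{PR}
Michal Parnas and Dana Ron.
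\newblock Approximating the minimum vertex cover in sublinear time and a connection to distributed algorithms.
\newblock {\em Theoretical Computer Science}, 381:183--196, 2007.

\bibitem{Solomon}
Shay Solomon.
\newblock Local algorithms for bounded degree sparsifiers in sparse graphs.
\newblock In {\em ITCS}, 2018.

\end{thebibliography}
\end{document}
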